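\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bk}{\mathbf{k}}

\begin{document}

\title{Doubly exponential bounds in the polynomial Brauer theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P_1,\ldots,P_k$ be arbitrary distinct nonzero integer polynomials with zero constant terms. We prove that if $N\geq \exp\exp(r^{C})$, with $C$ depending only on the polynomials, then every $r$-colouring of $\{1,\ldots,N\}$ contains a monochromatic configuration
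\[
y,\quad x,\quad x+P_1(y),\quad\ldots,\quad x+P_k(y).
\]
The bound is best possible, apart from the value of $C$, whenever one of the polynomials is nonlinear. The main new tool is a local inverse theorem on boxes in $\Z^D$ in which the size of the correlation does not decay with $D$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\bP=(P_1,\ldots,P_k)$ be a tuple of distinct nonzero polynomials in $\Z[y]$ with $P_i(0)=0$. By the polynomial van der Waerden theorem of Bergelson and Leibman~\cite{BL}, every finite colouring of $\mathbb{N}$ has a monochromatic progression $x,x+P_1(y),\ldots,x+P_k(y)$. Bergelson and McCutcheon~\cite{BM} showed that $y$ can be given the same colour, so that the configuration
\begin{equation}\label{eq:config}
y,\quad x,\quad x+P_1(y),\quad\ldots,\quad x+P_k(y)
\end{equation}
is partition regular. The case $P_i(y)=iy$ is Brauer's theorem, and the case $\bP=(y^2)$ is Bergelson's theorem~\cite{Berg-update} on the equation $x-y=z^2$. We write $R(\bP;r)$ for the least $N$ such that every $r$-colouring of $\{1,\ldots,N\}$ contains a monochromatic configuration~\eqref{eq:config} with distinct terms.

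For linear polynomials, Chapman and Prendiville~\cite{CP} and Sanders~\cite{Sanders-linear} bounded $R(\bP;r)$ by a double exponential. For $\bP=(y^2)$, Sanders~\cite{Sanders-squares} proved a triple exponential upper bound, following earlier work of Lindqvist~\cite{Lindqvist}, and recorded a double exponential lower bound.

For general $\bP$ much less is known, even if the colour of $y$ is ignored. Walters~\cite{Walters} gave a combinatorial proof of the polynomial van der Waerden theorem, and Shelah~\cite{Shelah} obtained primitive recursive bounds. Gowers repeatedly asked for a quantitative approach to polynomial progressions; see the discussion in~\cite{Prendiville}. Bounds of fixed tower height follow from density theorems for special families, such as homogeneous polynomials~\cite{Prendiville} and polynomials of distinct degrees~\cite{PP,Peluse}; see~\cite{AS,BGS} for more recent progress. Those theorems do not control the colour of $y$. Indeed, \eqref{eq:config} has no density version, as the odd numbers show for $\bP=(y^2)$. This leaves the following problem.

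\begin{problem}\label{prob}
Is $R(\bP;r)$ bounded, for every $\bP$, by a tower of exponentials whose height does not depend on $r$? If so, what is the correct height?
\end{problem}

Our main theorem gives a positive answer to the first question, and answers the second for every nonlinear family.

\begin{theorem}\label{thm:main}
Let $P_1,\ldots,P_k\in\Z[y]$ be distinct nonzero polynomials with zero constant terms. There is $C=C(\bP)$ such that for all $r\geq2$ we have
\[
R(\bP;r)\leq\exp\exp(r^{C}).
\]
If some $P_i$ has degree at least $2$, then also $R(\bP;r)\geq\exp\exp(cr)$ for some $c>0$ and all large $r$.
\end{theorem}

We add some comments on this statement.
\begin{enumerate}
\item No assumption is made on the degrees of the $P_i$ or on linear relations between them. For instance, the theorem covers $\{y,x,x+y,x+2y,x+y^2\}$.
\item The upper bound also applies to all polynomial van der Waerden numbers.
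\item The lower bound comes from the colouring recorded in~\cite{Sanders-squares}, so the content of the theorem is the upper bound. We do not determine the optimal exponent $C$.
\end{enumerate}

\subsection{An inverse theorem in high dimensions}

The proof rests on a result about functions on $\Z^D$ with $D$ large. For $t\in\mathbb{N}$ and $j\in\Z^D$, put
\[
t\star j=(tj_1,t^2j_2,\ldots,t^Dj_D).
\]
A \emph{cell} of side $M$ and step $t$ is a set $n+t\star[M]^D$ with $n\in\Z^D$, where $[M]=\{1,\ldots,M\}$. For $g\colon\Z^D\to[-1,1]$, define
\begin{align*}
\mu_{s,L}(g)&=\E_{v_1,\ldots,v_s\in[L]^D}\,g(v_1+\cdots+v_s),\\
\|g\|_{s,L}&=\sup_{b_1,\ldots,b_s}\Big|\E_{v_1,\ldots,v_s\in[L]^D}\,g(v_1+\cdots+v_s)\prod_{i=1}^s b_i(v_1,\ldots,v_s)\Big|.
\end{align*}
In the supremum, each $b_i$ takes values in $[-1,1]$ and does not depend on $v_i$. Thus $\|g\|_{s,L}$ is a cut norm version of the Gowers norm of order $s$.

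\begin{theorem}\label{thm:inverse}
For every $s\geq1$ there is $C=C(s)\geq 1$ with the following property. For each $D\geq C$ there is a positive integer $E=E(s,D)\leq\exp((\log D)^C)$ such that the following holds. Let $M\geq\exp(D^3)$ be an integer, let $L=M^E$, and let $g\colon\Z^D\to[-1,1]$. Then there is a random cell of side $M$, whose step $t$ always satisfies $t^DM\leq L$, such that the mean $\mathfrak m$ of $g$ on this cell obeys
\[
|\E\,\mathfrak m-\mu_{s,L}(g)|\leq \frac CD,\qquad \E\,|\mathfrak m|\geq\|g\|_{s,L}^{C}-\frac CD.
\]
\end{theorem}

This may be compared with Gowers's local inverse theorem on $\Z$~\cite{Gowers}. The two features that we need are that the correlation does not decay with $D$, and that $E$ is only quasipolynomial in $D$.

\section{Proof ideas}

A density increment argument for polynomial progressions meets a well-known obstacle. An increment may occur on an arithmetic progression whose step is much larger than its length, and such a progression contains no configuration $x,x+y,x+y^2$. We therefore work with the boxes
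\[
\{j_1q+j_2q^2+\cdots+j_Dq^D\colon\ j_1,\ldots,j_D\in[M]\},
\]
which are reminiscent of the combinatorial spaces in the polynomial Hales--Jewett theorem~\cite{BL-HJ,Walters}. However large $q$ is, such a box is almost invariant under shifts by $P_i(y)$, provided that $y$ lies in a box with the same $q$ and with smaller $D$ and $M$.

As in the linear case~\cite{CP,Sanders-linear}, we follow the maximal density of every colour on translates of the current box. We select a colour that is popular among the differences $y$, and treat its indicator function as an arbitrary bounded weight on $y$. The generalised von Neumann theorem of Section~\ref{sec:GVNT} removes this weight, and Theorem~\ref{thm:inverse} then gives a density increment of size $r^{-O(1)}$ on another box of the same shape. Each step divides $D$ by a constant, so initially $D=\exp(r^{O(1)})$. Consequently, any loss that is exponential in $D$ would cost an additional exponential in Theorem~\ref{thm:main}.

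This rules out proving Theorem~\ref{thm:inverse} by embedding $[L]^D$ in an interval. Instead we lower $s$ one unit at a time, by making a correlation function $c(h_1,\ldots,h_s)$, with $h_i\in\Z^D$, almost constant on a product of cells. If each $h_i$ is confined to a line parallel to a coordinate axis, then $c$ becomes a function of $s$ integers. The inverse theorem of Leng, Sah and Sawhney~\cite{LSS-inverse} approximates this function by nilsequences. A sampling argument in Section~\ref{sec:inverse} shows that $D^{O(1)}$ such restrictions control $c$ on an entire product of cells. It remains to make all the nilsequences almost constant at once. This is done in Section~\ref{sec:recurrence}, where Vinogradov's mean value theorem keeps the losses polynomial in $D$.

\section{Notation and preliminaries}

\subsection{Conventions}

We write $e(x)=e^{2\pi ix}$, and $\|x\|$ for the distance from $x\in\R$ to $\Z$. The symbol $\E$ denotes an average, and averages over lists count multiplicities. The notations $O(\cdot)$ and $\ll$ have their usual meaning. Implied constants may depend on $\bP$ and on the order $s$, but never on $D$ or $r$. In Subsection~\ref{sub:monomials} they are absolute. We put $P_0=0$ and $d=\max_i\deg P_i$.

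In Sections~\ref{sec:recurrence} and~\ref{sec:inverse}, $D$ is large in terms of $s$, and a quantity is called \emph{moderate} if it is at most $\exp((\log D)^{O(1)})$.

\subsection{Polynomial boxes}

For positive integers $q,D,M$, let $B(q,D,M)$ be the list of the numbers $\sum_{m=1}^Dj_mq^m$ with $j\in[M]^D$. Let
\[
S(q,D,R)=\Big\{\sum_{m=1}^Du_mq^m\colon\ u\in\Z^D,\ \sum_{m=1}^D|u_m|\leq R\Big\}.
\]
Shifting $[M]^D$ by a vector $u$ changes the average of a $1$-bounded function by at most $2\sum_m|u_m|/M$. Hence, if $|F|\leq1$ and $u\in S(q,D,R)$, then
\begin{equation}\label{eq:shift}
|\E_{z\in B(q,D,M)}(F(z+u)-F(z))|\leq 2R/M.
\end{equation}
We have $S(q,D,R)\cdot S(q,D',R')\subset S(q,D+D',RR')$. In particular, for $b\geq1$,
\begin{equation}\label{eq:compose}
q'\in S(q,a,b)\quad\Longrightarrow\quad S(q',D',R')\subset S(q,aD',b^{D'}R').
\end{equation}

\subsection{Gowers norms and nilsequences}

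For Gowers norms, nilmanifolds, Mal'cev bases, complexity and polynomial sequences we use the definitions of~\cite{GT,LSS-inverse}. The Lipschitz norm includes the supremum norm. We need the following result~\cite[Theorem 1.2]{LSS-inverse}.

\begin{lemma}[Leng--Sah--Sawhney]\label{le:LSS}
Let $\sigma\geq1$ and $0<\delta<1/2$. Let $f\colon[N]\to[-1,1]$ satisfy $\|f\|_{U^{\sigma+1}[N]}\geq\delta$. Then there are a degree $\sigma$ nilmanifold $G/\Gamma$ of dimension at most $\lambda$ and complexity at most $e^\lambda$, a polynomial sequence $g$, and a function $F\colon G/\Gamma\to\R$ of Lipschitz norm at most $1$, such that
\[
\E_{n\in[N]}f(n)F(g(n)\Gamma)\geq e^{-\lambda},\qquad\text{where}\quad \lambda=(2+\log(1/\delta))^{O_\sigma(1)}.
\]
\end{lemma}

A \emph{moderate nilsequence} on $\Z^n$ is a function $F(g(\cdot)\Gamma)$, where $g\colon\Z^n\to G$ is polynomial, $F$ is real with Lipschitz norm at most $1$, and $G/\Gamma$ has degree $O(1)$, dimension $(\log D)^{O(1)}$ and moderate complexity. On such a nilmanifold, consider two group elements whose Mal'cev coordinates are bounded and differ by at most $\varepsilon$. Their distance is at most a moderate multiple of $\varepsilon$; see~\cite[Lemma B.3]{Leng}.

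\subsection{Vinogradov's mean value theorem}

Let $J_{\ell,n}(P)$ be the number of solutions in $[P]$ of the system $\sum_{i\leq\ell}(x_i^m-y_i^m)=0$, $1\leq m\leq n$. We use the classical explicit estimate~\cite[Chapter VI, Theorem 1]{Karatsuba} with $20n^2$ iterations.

\begin{lemma}\label{le:VMVT}
There is an absolute constant $C_0$ such that for $n\geq2$, $\ell=20n^3$ and $P\geq1$ we have
\[
J_{\ell,n}(P)\leq\exp(n^{C_0})P^{2\ell-n(n+1)/2+1/(100n)}.
\]
\end{lemma}

\section{A weighted generalised von Neumann theorem}\label{sec:GVNT}

The result of this section bounds a polynomial average with an arbitrary weight by a cut norm along a polynomial box.

\begin{proposition}\label{prop:GVNT}
There are positive integers $a,s,C$, depending only on $\bP$, with the following property. Let $0<\beta\leq1/2$, let $D'\geq C/\beta$, $D=adD'$ and $L\geq\exp(D^3)$, and put
\[
X=x_0+B(q,D,L^{4d}),\qquad Y=B(q,aD',L^2)
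\]
for some $x_0\in\Z$ and $q\in\mathbb{N}$. Suppose that $\theta,f_0,\ldots,f_k\colon\Z\to[-1,1]$ satisfy
\[
\Big|\E_{x\in X}\E_{y\in Y}\,\theta(y)\prod_{i=0}^kf_i(x+P_i(y))\Big|\geq\beta,
\]
and let $f$ be any one of the $f_i$. Then there is a positive $q'\in S(q,a,\beta^{-C})$ such that
\[
\E_{x\in X}\|g_x\|_{s,L}\geq\beta^{C},\qquad\text{where}\quad g_x(n)=f\Big(x+\sum_{m=1}^{D'}n_m(q')^m\Big)\quad(n\in\Z^{D'}).
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: Reduction to linear polynomials.} We use Bergelson's PET induction~\cite{Berg-PET}. At each stage we have an inequality
\begin{equation}\label{eq:PET}
\Big|\E_{x\in X}\E_{y\in Y}\,\theta'(y)F_0(x)\prod_{Q\in\mathcal Q}F_Q(x+Q(y))\Big|\geq\beta'\geq\beta^{O(1)}.
\end{equation}
Here all the functions take values in $[-1,1]$, and $\mathcal Q$ is a set of nonzero polynomials without constant terms. One member $Q^*\in\mathcal Q$ has maximal degree and satisfies $F_{Q^*}=f$.

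Each member of $\mathcal Q$ will be a sum of $O(1)$ polynomials $\pm(P_i(y+hq)-P_i(hq))$ with $|h|\leq\beta^{-O(1)}$. Its values on $Y$ therefore lie in $S(q,D,L^{3d})$. By~\eqref{eq:shift}, we may shift $x$ by such a value at a cost of $O(1/L)$. This and all similar errors below are negligible, since $L\geq\exp(\beta^{-3})$.

To start, let $f=f_i$, choose $j\neq i$ maximising $\deg(P_i-P_j)$, and replace $x$ by $x-P_j(y)$. This gives~\eqref{eq:PET} with $Q^*=P_i-P_j$.

Suppose now that $\deg Q^*\geq2$. Replace $y$ by $y+hq$, average over $h\in[H]$ with $H$ a large multiple of $(\beta')^{-2}$, and apply the Cauchy--Schwarz inequality in $(x,y)$ to remove $F_0$. Writing
\[
\Theta(x,y)=\theta'(y)\prod_{Q\in\mathcal Q}F_Q(x+Q(y)),
\]
we obtain an integer $h$ with $|h|<H$ and
\[
\E_{x\in X}\E_{y\in Y}\,\Theta(x,y)\Theta(x,y+hq)\geq(\beta')^2/8.
\]
Moreover, $h$ can be chosen outside any prescribed set of $O(1)$ values.

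Put $\tau Q(y)=Q(y+hq)-Q(hq)$. For a given $Q$, the identity $\tau Q=Q^*$ holds for at most one $h$, as one sees from the coefficient of $y^{\deg Q^*-1}$. So we may assume that $Q^*\notin\tau\mathcal Q$. We absorb the constants $Q(hq)$ into the functions and multiply together functions attached to the same polynomial. The result is an average over the family $\mathcal Q\cup\tau\mathcal Q$ in which the function attached to $Q^*$ is still $f$.

Among the members of $\mathcal Q\cup\tau\mathcal Q$ of least degree, choose $R$ maximising $\deg(Q^*-R)$, and replace $x$ by $x-R(y)$. We claim that $Q^*-R$ is nonzero and has maximal degree among the polynomials $Q-R$. This is clear if $\deg R<\deg Q^*$. Otherwise all members have the same degree, and the claim follows from $\tau Q^*\neq Q^*$ and
\[
\deg(Q-R)\leq\max(\deg(Q-Q^*),\deg(Q^*-R)).
\]
We have thus recovered~\eqref{eq:PET} for a new family.

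Let $\nu_m$ be the number of distinct leading coefficients among the members of degree $m$. The operation just described leaves $\nu_m$ unchanged for $m>\deg R$ and reduces $\nu_{\deg R}$ by one. So $(\nu_d,\ldots,\nu_1)$ decreases lexicographically, while the size of the family at most doubles. Hence the process stops after a number of steps bounded in terms of $d$ and $k$, and at that point $\deg Q^*=1$.

\textbf{Step 2: The linear case.} Write $Q^*(y)=w^*y$. Let $\mathcal W$ consist of $0$ and the coefficients of the other members of $\mathcal Q$, so that $w^*\notin\mathcal W$. Each of these coefficients is a sum of $O(1)$ terms $\pm P_i'(hq)$. Set
\[
q'=q\prod_{w\in\mathcal W}|w^*-w|.
\]
If $a$ and $C$ are large enough, then $q'$, $q'/(w^*-w)$ and $wq'/(w^*-w)$ lie in $S(q,a,\beta^{-C})$ for all $w\in\mathcal W$. So for $v\in B(q',D',L)$ the integers $v$, $v/(w^*-w)$ and $wv/(w^*-w)$ lie in $S(q,aD',L^{3/2})$.

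Let $v_*$ and $v_w$ $(w\in\mathcal W)$ range independently over $B(q',D',L)$. By~\eqref{eq:shift}, we may substitute
\[
y\mapsto y+\sum_{w\in\mathcal W}\frac{v_w}{w^*-w},\qquad x\mapsto x+v_*-\sum_{w\in\mathcal W}\frac{wv_w}{w^*-w}
\]
at a cost of $O(L^{-1/2})$. The argument of $f$ becomes $x+w^*y+v_*+\sum_wv_w$. The factor belonging to $w$ does not depend on $v_w$, and the weight does not depend on $v_*$. By adding further variables of the same kind as $v_*$, we can make the number $s$ of variables depend only on $\bP$. Therefore
\[
\E_{x\in X}\E_{y\in Y}\|g_{x+w^*y}\|_{s,L}\geq\beta^{O(1)}.
\]
Replacing $x$ by $x-w^*y$ finishes the proof.
\end{proof}

\section{Recurrence estimates}\label{sec:recurrence}

\subsection{Small fractional parts of monomials}\label{sub:monomials}

We need a simultaneous approximation result in the style of Schmidt~\cite{Schmidt}, with polynomial dependence on the degree as well as on the number of monomials. We begin with an exponential sum estimate, proved by the bilinear method of Vinogradov and Korobov (compare~\cite[Section 8.5]{IK}).

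\begin{lemma}\label{le:weyl}
There is an absolute constant $C$ with the following property. Let $n\geq2$, $0<\eta\leq1/2$ and $\Lambda\geq\eta^{-n^C}$, and let $P$ be an integer with $\Lambda^2\leq P\leq\Lambda^{6n}$. Suppose that $\gamma_1,\ldots,\gamma_n\in\R$ satisfy
\[
\Big|\E_{a,b\in[P]}\,e\Big(\sum_{m=1}^n\gamma_m(ab)^m\Big)\Big|\geq\eta.
\]
Then for every $m\in[n]$ there is a positive integer $\kappa\leq4\Lambda$ with $\|\kappa\gamma_m\|\leq\Lambda^5P^{-2m}$.
\end{lemma}

\begin{proof}
Let $\ell=20n^3$, $J=J_{\ell,n}(P)$ and $L_m=\ell P^m$. For $\lambda\in\Z^n$, let $\nu(\lambda)$ count the solutions in $[P]$ of $\sum_{i\leq\ell}(x_i^m-y_i^m)=\lambda_m$, $m\in[n]$. Then $\nu\leq J$ and $\sum_\lambda\nu(\lambda)=P^{2\ell}$, and $\nu$ is supported where $|\lambda_m|\leq L_m$. H\"older's inequality, applied in $a$ and then in $\lambda$, gives
\[
(\eta P^2)^{4\ell^2}\leq P^{8\ell^2-4\ell}J\sum_{|\lambda_m|\leq L_m}\Big|\sum_{a\in[P]}e\Big(\sum_m\gamma_m\lambda_ma^m\Big)\Big|^{2\ell}.
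\]
Majorise the condition on $\lambda_m$ by the weight $2\max(0,1-|\lambda_m|/(2L_m))$. Its Fourier transform at $\theta$ lies between $0$ and $4L_m\min(1,(4L_m\|\theta\|)^{-2})$. Expanding the power and using $\nu\leq J$ again, we get
\[
\eta^{4\ell^2}\leq P^{-4\ell}J^2\prod_{m=1}^n12L_m^2\rho_m,\qquad \rho_m=\E_{|u|\leq L_m}\min\big(1,(4L_m\|\gamma_mu\|)^{-2}\big).
\]
By Lemma~\ref{le:VMVT}, the right-hand side is at most $(12\ell^2)^n\exp(2n^{C_0})\Lambda^{1/8}\prod_m\rho_m$. Hence $\rho_m\geq1/\Lambda$ for each $m$, provided that $C$ is large.

Fix $m$ and write $L=L_m$ and $\gamma=\gamma_m$. At least $L/\Lambda$ integers $u\in[-L,L]$ satisfy $\|\gamma u\|\leq\Lambda/L$. Two of them differ by some positive $\kappa\leq4\Lambda$, and so $\theta=\|\kappa\gamma\|\leq2\Lambda/L$. We may assume that $\theta>0$.

As $u\in[-L,L]$ runs through a residue class modulo $\kappa$, the number $\gamma u$ moves modulo $1$ in steps of length $\theta$, over a total distance of at most $4\Lambda$. It passes through the interval $[-\Lambda/L,\Lambda/L]$ at most $6\Lambda$ times, and each passage contains at most $4\Lambda/(L\theta)$ points. Thus
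\[
L/\Lambda\leq4\Lambda\cdot6\Lambda\cdot4\Lambda/(L\theta),
\]
which gives $\theta\leq96\Lambda^4L^{-2}\leq\Lambda^5P^{-2m}$.
\end{proof}

\begin{lemma}\label{le:monomials}
There is an absolute constant $C$ with the following property. Let $n,R\geq2$ be integers, let $\alpha_1,\ldots,\alpha_n\in\R$, and let $m_1,\ldots,m_n\in[n]$. Then some positive integer $t\leq R^{n^C}$ satisfies $\|\alpha_it^{m_i}\|\leq1/R$ for all $i$.
\end{lemma}

\begin{proof}
Put $H=(10nR)^3$ and $\eta=\frac14(2H+1)^{-n}$, and consider
\[
\Phi(x)=\prod_{i=1}^n\cos^{2H}(\pi x_i)=\sum_{\bk\in[-H,H]^n}c_{\bk}\,e(\bk\cdot x).
\]
The $c_\bk$ are nonnegative, their sum is $1$, and $c_0\geq4\eta$. If $\|x_i\|>1/R$ for some $i$, then $\Phi(x)\leq\exp(-8H/R^2)\leq\eta$. Take $\Lambda=R^{n^{C'}}$, with $C'$ a large absolute integer. Then $\Lambda\geq(nH)^n$, and $\Lambda$ is large enough for Lemma~\ref{le:weyl}.

Let $I_m=\{i\colon m_i=m\}$. We maintain positive integers $Q,P$ and subspaces $W_m\subset\R^n$. Each $W_m$ is spanned by integer vectors in $[-H,H]^n$ supported on $I_m$, and
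\begin{equation}\label{eq:trivial}
\|Q^m\,\bk\cdot\alpha\|\leq\frac{P^{-2m}}{10n}\qquad\text{for all integer }\bk\in W_m\cap[-H,H]^n.
\end{equation}
Initially $Q=1$, $P=\Lambda^{6n}$ and $W_m=\{0\}$. Write
\[
\sigma(\bk)=\E_{a,b\in[P]}\,e\Big(\sum_ik_i\alpha_i(Qab)^{m_i}\Big).
\]

Suppose that $|\sigma(\bk)|\geq\eta$ for some integer $\bk\in[-H,H]^n$ outside $\bigoplus_mW_m$. For some $m$, the restriction $\bk_*$ of $\bk$ to $I_m$ is not in $W_m$. Lemma~\ref{le:weyl} gives $\kappa\leq4\Lambda$ with $\|\kappa Q^m\bk_*\cdot\alpha\|\leq\Lambda^5P^{-2m}$. We add $\bk_*$ to the basis of $W_m$.

By Cramer's rule there is a positive integer $\Delta\leq\Lambda$ with the following property. For every integer $\bk'\in[-H,H]^n$ in the enlarged space, $\Delta\bk'$ is a combination of the basis vectors with integer coefficients of modulus at most $\Lambda$. Hence
\[
\|(Q\kappa\Delta)^m\bk'\cdot\alpha\|\leq\Delta^{m-1}\cdot n\Lambda\cdot(4\Lambda)^m\Lambda^5P^{-2m}\leq\frac{(P/\Lambda^5)^{-2m}}{10n}.
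\]
So~\eqref{eq:trivial} holds for the enlarged space after we replace $(Q,P)$ by $(Q\kappa\Delta,P/\Lambda^5)$. It persists for the other spaces, since $\kappa\Delta\leq\Lambda^3$.

There can be at most $n$ such updates. Thus we always have $P\geq\Lambda^n$ and $QP^2\leq\Lambda^{12n}$. When the process stops, \eqref{eq:trivial} gives $\operatorname{Re}\sigma(\bk)\geq0$ for $\bk\in\bigoplus_m W_m$, and $|\sigma(\bk)|<\eta$ for the remaining $\bk$. Therefore
\[
\E_{a,b\in[P]}\,\Phi\big((\alpha_i(Qab)^{m_i})_{i\leq n}\big)\geq c_0-\eta>\eta,
\]
and we can take $t=Qab$ for some $a,b\in[P]$.
\end{proof}

\subsection{Nilsequences on cells}

A \emph{product cell} in $(\Z^D)^s$ is a product of $s$ cells with the same side and the same step. We parametrise it by $([M]^D)^s$ in the natural way. A product cell of step $t'$ in these parameters is a product cell of step $tt'$ in the original variables.

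The next lemma adapts~\cite[Lemma 2.1]{LSS-Szemeredi}, whose authors credit the induction along the filtration to Green and Tao.

\begin{lemma}\label{le:partition}
Suppose that we are given a moderate number of moderate nilsequences on $(\Z^D)^s$. There is a moderate integer $E$, depending only on the bounds implicit in this hypothesis, such that the following holds for all integers $M\geq\exp(D^3)$. Apart from a proportion $O(1/M)$ of its points, $([M^E]^D)^s$ can be partitioned into product cells of side $M$, with steps satisfying $t^DM\leq M^E$, on each of which each nilsequence varies by at most $M^{-1/2}$.
\end{lemma}

\begin{proof}
Let $\sigma=O(1)$ bound the degrees. We first describe one \emph{round}. Its input is a moderate number of real polynomials $p$ on $(\Z^D)^s$ of degree at most $m$, where $1\leq m\leq\sigma$.

On a product cell of step $t$, each coefficient of degree $m$ is multiplied by a power of $t$ with exponent in $[\sigma D]$. By Lemma~\ref{le:monomials}, there is $t\leq M^{E'}$, with $E'$ a moderate integer, for which all the resulting coefficients are within $M^{-\sigma-2}$ of integers. Put $E_0=DE'+3$. All but a proportion $1/M$ of $([M^{E_0}]^D)^s$ can be tiled by product cells of side $M$ and step $t$. In the parameters of each of them,
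\[
p=p_{\mathrm{int}}+p_{\mathrm{sml}}+p'.
\]
Here all three polynomials have degree at most $m$, the first has integer coefficients, the second is at most $1/M$ in modulus on the product cell, and $\deg p'<m$.

Perform $m$ rounds, applying each one separately inside the product cells of the previous round. Each $p$ is then the sum of an integer polynomial and a polynomial $\xi$ that stays within $\sigma/M$ of a constant in $[0,1)$. Both summands have degree at most $m$.

Now let $F(g(\cdot)\Gamma)$ be one of the nilsequences, with filtration $(G_m)$ and Mal'cev basis $(X_l)$. Let $I_m$ index the basis vectors in $\log G_m$ but not in $\log G_{m+1}$. Suppose that on the current product cell
\[
g=a_1\cdots a_{m-1}\,g_m\,\gamma,
\]
where $\gamma$ takes values in $\Gamma$ and $g_m$ is a polynomial sequence with values in $G_m$. This holds for $m=1$.

The coordinates $p_l$ $(l\in I_m)$ of $g_m$ describe its image in the abelian group $G_m/G_{m+1}$, so they are polynomials of degree at most $m$. Perform $m$ rounds, for all the nilsequences together, to write $p_l=\xi_l+\pi_l$ with $\pi_l$ an integer polynomial and $\xi_l$ as above. Put
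\[
a_m=\prod_{l\in I_m}\exp(\xi_lX_l),\qquad\gamma_m=\prod_{l\in I_m}\exp(\pi_lX_l),\qquad g_{m+1}=a_m^{-1}g_m\gamma_m^{-1}.
\]
Then $\gamma_m$ takes values in $\Gamma$, and $g_{m+1}$ takes values in $G_{m+1}$. The latter is a polynomial sequence, because polynomial sequences form a group~\cite[Section 6]{GT}. This gives the factorisation for $m+1$.

In all we use $\sigma(\sigma+1)/2$ rounds. We take $E=E_0^{\sigma(\sigma+1)/2}$, so that the last round has side $M$. At the end $g\Gamma=a_1\cdots a_\sigma\Gamma$, and the Mal'cev coordinates of $a_1\cdots a_\sigma$ are the $\xi_l$. They are bounded and vary by $O(1/M)$. So each nilsequence varies by at most a moderate multiple of $1/M$, which is less than $M^{-1/2}$.
\end{proof}

\section{Proof of the inverse theorem}\label{sec:inverse}

\subsection{Cubic functions}

\begin{definition}
A function $c\colon(\Z^D)^s\to[-1,1]$ is \emph{cubic} if
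\[
c(h_1,\ldots,h_s)=\int_X\prod_{\omega\in\{0,1\}^s}T^{\omega_1h_1+\cdots+\omega_sh_s}f_\omega\,d\nu,
\]
where $T$ is a measure-preserving action of $\Z^D$ on a finite probability space $(X,\nu)$, the $f_\omega$ take values in $[-1,1]$, and $T^hf=f\circ T^h$.
\end{definition}

Translates and negatives of cubic functions are cubic. So are products and finite convex combinations, as one sees by taking products and disjoint unions of the spaces $X$. Let $\mathbf e_1,\ldots,\mathbf e_D$ be the standard basis of $\Z^D$.

\begin{lemma}\label{le:approx}
Let $c$ be cubic, let $\bm\in[D]^s$, and put $p(a)=c(a_1\mathbf e_{m_1},\ldots,a_s\mathbf e_{m_s})$ for $a\in\Z^s$. Let $M\geq1$ and $D^{-O(1)}\leq\eta\leq1/2$. Then there is a function $\widetilde p$, which is a moderate multiple of an average of moderately many moderate nilsequences, such that
\[
\E_{a\in[M]^s}|p(a)-\widetilde p(a)|\leq\eta.
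\]
\end{lemma}

\begin{proof}
We first bound the correlation of $p$ with a weight by a Gowers norm of the weight. For one variable this is the generalised von Neumann theorem in~\cite[Section 4]{Teravainen}; see also~\cite{Frantzikinakis}.

Let $\theta\colon\Z^s\to[-1,1]$ be supported on $[M]^s$. We have $p(a)=\int\prod_\omega T^{\phi_\omega(a)}f_\omega\,d\nu$ for some homomorphisms $\phi_\omega\colon\Z^s\to\Z^D$. In $\sum_a\theta(a)p(a)$, replace $a$ by $a+\sum_\omega v_\omega$, average over $v_\omega\in[M]^s$, and compose the integrand with $T^{-\sum_\omega\phi_\omega(v_\omega)}$. The factor $f_\omega$ then does not depend on $v_\omega$. Only $O(M^s)$ values of $a$ contribute, so
\[
|\E_{a\in[M]^s}\theta(a)p(a)|\ll\max_{a}\|\theta(a+\cdot)\|_{2^s,M}.
\]

Let $\iota(a)=\sum_ia_i(KM)^{i-1}$, where $K=O(1)$ is so large that $\iota$ is injective on all the points that occur. Let $\widetilde\theta$ equal $\theta\circ\iota^{-1}$ on $\iota([M]^s)$ and $0$ elsewhere. It is supported on $[N]$ for some $N\ll M^s$. In a cyclic group of order a large multiple of $N$, the set $\iota([M]^s)$ has density $\gg1$. We absorb its indicator functions into the $b_i$ and apply the Cauchy--Schwarz inequality $2^s$ times. This gives
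\[
|\E_{a\in[M]^s}\theta(a)p(a)|\ll\|\widetilde\theta\|_{U^{2^s}[N]}.
\]

By Lemma~\ref{le:LSS}, there are a moderate $\Lambda$ and a symmetric family $\Psi$ of moderate nilsequences on $\Z^s$ such that, for every $\theta$ as above,
\[
\E_{[M]^s}\,\theta p\leq\eta/3+\Lambda\sup_{\psi\in\Psi}\E_{[M]^s}\,\theta\psi.
\]
By the Hahn--Banach theorem (as in~\cite{Gowers-HB}), $p$ is within $2\eta/3$ in $L^1$ of $\Lambda$ times a convex combination of members of $\Psi$. Replace this combination by the average of $\lceil(3\Lambda/\eta)^2\rceil$ independent samples from it. The expected additional error is at most $\eta/3$.
\end{proof}

\subsection{From coordinate axes to cells}

The following proposition is the key step. Its proof uses random sampling to transfer almost periodicity, somewhat in the spirit of Croot and Sisask~\cite{CS}.

\begin{proposition}\label{prop:lower}
There is a moderate integer $E$, depending only on $s$ and $D$, with the following property. Let $M\geq\exp(D^3)$ be an integer, let $M_1=M^E$ and $M_2=M_1^2$, and let $c\colon(\Z^D)^s\to[-1,1]$ be cubic. Then there are $h^*\in(\Z^D)^s$ and $t\in\mathbb N$ with $t^DM\leq M_1$ such that
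\[
\big|\E_{j_1,\ldots,j_s\in[M]^D}\,c\big(h^*+(t\star j_1,\ldots,t\star j_s)\big)\big|\geq\E_{h\in([M_2]^D)^s}|c(h)|-O(1/D).
\]
\end{proposition}

\begin{proof}
Write $\pi_m(v)=v_m\mathbf e_m$ for $v\in\Z^D$.

\textbf{Step 1: Sampling one variable.} Fix a cubic function $g$ together with a representation of it. Fix also an index $i\in[s]$ and a list $H$ of points of $[M_2]^D$. Write $g(h,w)$, where $h$ is the $i$th variable and $w$ denotes the others. Separating the vertices $\omega$ according to $\omega_i$, we have
\[
g(h,w)=\langle T^ha_w,b_w\rangle,\qquad b_w=\prod_{\omega\colon\omega_i=0}T^{\omega\cdot w}f_\omega,
\]
with $|a_w|,|b_w|\leq1$. Put $\zeta_{h,w}=T^{-h}b_w\otimes T^{-h}b_w\in L^2(X\times X)$, and define
\[
g^\circ(w)=\tfrac14\big\|\E_{h\in H}\,\zeta_{h,w}-\E_{h\in[M_2]^D}\,\zeta_{h,w}\big\|_2^2.
\]
We regard $g^\circ$ as a function on $(\Z^D)^s$ that is independent of the $i$th variable. It is cubic, because it is a convex combination of the cubic functions $w\mapsto\pm\langle T^{-h}b_w,T^{-h'}b_w\rangle^2$. If $H$ consists of independent uniformly random points, then for each $w$ the expectation of $g^\circ(w)$ is at most $1/|H|$.

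For $z,v\in\Z^D$, let
\[
\rho_H(z,v)=\E_{h\in H}|g(h+z+v,w)-g(h+z,w)|^2,
\]
and let $\rho(z,v)$ be the same average over $h\in[M_2]^D$. The quantity being averaged is $\langle\zeta_{h,w},\xi\otimes\xi\rangle$, where $\xi=T^{z+v}a_w-T^za_w$. Hence, simultaneously for all $z$ and $v$,
\[
|\rho_H(z,v)-\rho(z,v)|\leq8g^\circ(w)^{1/2}.
\]

Suppose that $z,z_1,\ldots,z_D,v\in\Z^D$ have all coordinates at most $M_1$ in modulus. Telescoping over the coordinates of $v$ and using the approximate shift invariance of $[M_2]^D$, we get
\[
\rho(z,v)\leq D\sum_{m=1}^D\rho(z_m,\pi_mv)+O(D^3/M_1).
\]
Consequently,
\begin{equation}\label{eq:sample}
\rho_H(z,v)\leq D\sum_{m=1}^D\rho_H(z_m,\pi_mv)+O\big(D^2g^\circ(w)^{1/2}+D^3/M_1\big).
\end{equation}

\textbf{Step 2: Choosing the samples.} Put $\eta=D^{-8\cdot4^s}$ and $\mathcal F_s=(c)$. For $i=s,s-1,\ldots,1$, let $H_i$ be a new list of $\eta^{-2}D^s|\mathcal F_i|$ independent uniformly random points of $[M_2]^D$. Let $\mathcal F_{i-1}$ be the list that contains, for each $g\in\mathcal F_i$, the following cubic functions:
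\begin{itemize}
\item the translates of $g$ in the $i$th variable by the points of $H_i$;
\item the function $g^\circ$ formed with the index $i$ and the list $H_i$.
\end{itemize}
Then $|\mathcal F_0|\leq D^{O(1)}$. Write $H_{\leq i}=H_1\times\cdots\times H_i\times\{0\}^{s-i}$.

Let $n=(n_1,\ldots,n_s)$ be uniform on $([M_1]^D)^s$. For $\bm\in[D]^s$, put $z_\bm=(\pi_{m_1}n_1,\ldots,\pi_{m_s}n_s)$, and let $\mathbf 1=(1,\ldots,1)$. Consider
\[
\mathcal A=\E_{h\in H_{\leq s}}\E_n|c(h+z_{\mathbf 1})|,\qquad
\mathcal E=\sum_{i=1}^s\sum_{g\in\mathcal F_i}\sum_{\bm\in[D]^s}\E_{h\in H_{\leq i-1}}\E_n\,g^\circ(h+z_\bm).
\]
The list $H_i$ is independent of $\mathcal F_i$ and of $H_1,\ldots,H_{i-1}$. So the expectation of $\mathcal E$ is at most $s\eta^2$. The expectation of $\mathcal A$ is $\E_{h\in([M_2]^D)^s}|c(h)|+O(1/M_1)$. Fix lists for which $\mathcal A-\mathcal E/\eta$ is at least its expectation. Since $\mathcal A\leq1$, we then have
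\begin{equation}\label{eq:choice}
\mathcal E\ll\eta,\qquad\mathcal A\geq\E_{h\in([M_2]^D)^s}|c(h)|-O(\eta).
\end{equation}

\textbf{Step 3: Choosing the partition.} For $g\in\mathcal F_0$ and $\bm\in[D]^s$, the function $n\mapsto g(z_\bm)$ depends on only $s$ coordinates of $n$. Lemma~\ref{le:approx} approximates it to within $\eta$ in $L^1$. Apply Lemma~\ref{le:partition} to all the nilsequences that arise. Their number and complexity are moderate, independently of $c$ and $M$, and this determines $E$.

We obtain a partition of $([M_1]^D)^s$ into product cells of side $M$ and singletons. The singletons make up a proportion at most $\eta$, and every approximant varies by at most $\eta$ on every part.

Let $n'$ be a uniformly random point of the part containing $n$, and put $v=n'-n$. An \emph{$i$-move for $\bm$} is a random vector $u=(u_1,\ldots,u_s)$ such that $u_l=v_l$ for $l\leq i$, while for each $l>i$ either $u_l=0$ identically or $u_l=\pi_{m_l}v_l$ identically. Define
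\[
\Omega_i=\max\ \E_{h\in H_{\leq i}}\E_{n,n'}|g(h+z_\bm+u)-g(h+z_\bm)|^2,
\]
where the maximum is over $g\in\mathcal F_i$, over $\bm\in[D]^s$, and over $i$-moves $u$ for $\bm$.

If $u$ is a $0$-move, then $z_\bm+u$ is obtained from $z_\bm$ by replacing some of the $n_l$ with $n_l'$. The parts are product sets, so this replacement turns $n$ into another uniformly distributed point that lies in the same part. Hence $\Omega_0\ll\eta$.

\textbf{Step 4: Propagation.} We claim that for $1\leq i\leq s$,
\begin{equation}\label{eq:rec}
\Omega_i\ll D^3\big(\Omega_{i-1}^{1/4}+\eta^{1/2}\big).
\end{equation}
Fix $g\in\mathcal F_i$, a tuple $\bm$, and an $i$-move $u$ for $\bm$. Let $\bm(m)$ be $\bm$ with its $i$th entry changed to $m$. Let $u^0$ and $u^m$ be $u$ with its $i$th entry changed to $0$ and to $\pi_mv_i$, respectively. Both are $(i-1)$-moves for $\bm(m)$.

In what follows, $\E$ averages over $h\in H_{\leq i}$ and $n,n'$. The translates of $g$ by $H_i$ belong to $\mathcal F_{i-1}$, so
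\begin{align}
\E|g(h+z_\bm+u^0)-g(h+z_\bm)|^2&\leq\Omega_{i-1},\label{eq:first}\\
\E|g(h+z_{\bm(m)}+u^m)-g(h+z_{\bm(m)}+u^0)|^2&\leq4\Omega_{i-1}\qquad(m\in[D]).\label{eq:second}
\end{align}
Let $w$ denote the entries of $h+z_\bm+u$ other than the $i$th. These entries are the same for both points in~\eqref{eq:second}, and they do not depend on $h_i$. Since $g^\circ\in\mathcal F_{i-1}$, we get from~\eqref{eq:choice} that
\[
\E\,g^\circ(w)\leq\E\,g^\circ(h+z_\bm)+\Omega_{i-1}^{1/2}\ll\eta+\Omega_{i-1}^{1/2}.
\]
Apply~\eqref{eq:sample} with $H=H_i$, with $z=\pi_{m_i}n_i$ and $z_m=\pi_mn_i$, and with $v_i$ in place of $v$. Averaging over the remaining variables and using~\eqref{eq:second}, we obtain
\[
\E|g(h+z_\bm+u)-g(h+z_\bm+u^0)|^2\ll D^2\Omega_{i-1}+D^2\big(\eta+\Omega_{i-1}^{1/2}\big)^{1/2}+D^3/M_1.
\]
Together with~\eqref{eq:first} and the trivial bound $\Omega_{i-1}\leq4$, this proves~\eqref{eq:rec}.

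\textbf{Step 5: Conclusion.} By~\eqref{eq:rec} and induction, $\Omega_i\ll D^4\eta^{4^{-i}}$. In particular $\Omega_s\ll D^{-4}$. As $v$ is an $s$-move, it follows that
\[
\E_{h\in H_{\leq s}}\E_n\big|\E_{n'}\,c(h+z_{\mathbf 1}-n+n')\big|\geq\mathcal A-O(D^{-2}).
\]
The singletons contribute at most $\eta$ to the left-hand side. So, with a further loss of $\eta$, the inequality holds for some $h$ and some $n$ whose part is a product cell. We parametrise that product cell and apply~\eqref{eq:choice}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:inverse}}

We use induction on $s$. For $s=1$ we have $\|g\|_{1,L}=|\mu_{1,L}(g)|$, so we can take $E=1$ and the cell $[L]^D$.

Suppose that the theorem holds for $s$, and put $M'=M^{E(s,D)}$. Let $M_1$ and $M_2=M_1^2$ be the numbers associated with $M'$ in Proposition~\ref{prop:lower}, and let $L=M_1^3$. Then $L$ is a moderate power of $M$, and this defines $E(s+1,D)$.

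In the definition of $\|g\|_{s+1,L}$, write $y=v_{s+1}$ and $x=v_1+\cdots+v_s$. For $i\leq s$, replace $v_i$ by $v_i+u_i$ and average over $u_i\in[M_2]^D$. This costs $O(D/M_1)$. Apply the Cauchy--Schwarz inequality once in each $u_i$ to remove $b_1,\ldots,b_s$, and denote the second copy of $u_i$ by $h_i$. The remaining factors $b_{s+1}$ do not depend on $y$. Therefore
\begin{equation}\label{eq:CS}
\|g\|_{s+1,L}^{2^s}\leq\E_{x}\,\E_{u,h\in([M_2]^D)^s}|c_{x,u}(h)|+O(D/M_1),
\end{equation}
where
\[
c_{x,u}(h)=\E_{y\in(\Z/L\Z)^D}\prod_{\omega\in\{0,1\}^s}\widetilde g_x\Big(y+\sum_{\omega_i=0}u_i+\sum_{\omega_i=1}h_i\Big).
\]
Here $\widetilde g_x$ is the function on $(\Z/L\Z)^D$ that agrees with $g(x+\cdot)$ on $[L]^D$. The passage to $\widetilde g_x$ affects only a proportion $O(D/M_1)$ of the points $y$.

The function $c_{x,u}$ is cubic. Let $h^*$ and $t=t(x,u)$ be given by Proposition~\ref{prop:lower}. In the product defining $c_{x,u}(h^*+(t\star j_1,\ldots,t\star j_s))$, every factor with $\omega\neq(1,\ldots,1)$ is independent of some $j_i$. After translating $y$, we deduce that
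\[
\E_h|c_{x,u}(h)|\leq\E_{y\in(\Z/L\Z)^D}\|\widetilde g_x(y+t\star\cdot)\|_{s,M'}+O(1/D).
\]
Since $t^DM'\leq M_1$, we can replace $\widetilde g_x$ by $g(x+\cdot)$ and average over $y\in[L]^D$, at a cost of $O(DM_1/L)$.

Define the random function $g'(j)=g(x+y+t(x,u)\star j)$. By~\eqref{eq:CS},
\[
\E\|g'\|_{s,M'}\geq\|g\|_{s+1,L}^{2^s}-O(1/D).
\]
Moreover, $y$ is uniform on $[L]^D$ and independent of $(x,u)$, so
\[
\E\,\mu_{s,M'}(g')=\mu_{s+1,L}(g)+O(DM_1/L).
\]
Apply the induction hypothesis to $g'$. A cell for $g'$ of side $M$ and step $t'$ corresponds to a cell for $g$ of side $M$ and step $tt'$, and $(tt')^DM\leq t^DM'\leq L$. The two required estimates now follow from the last two displays and Jensen's inequality.\qed

\section{Proof of the main theorem}

For a finite set $A\subset\Z$, define its maximal density
\[
\delta_A(q,D,M)=\max_{x\in\Z}\,\E_{z\in B(q,D,M)}1_A(x+z).
\]
By~\eqref{eq:shift}, if $B(q',D',M')\subset S(q,D,R)$, then
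\begin{equation}\label{eq:mono}
\delta_A(q',D',M')\geq\delta_A(q,D,M)-2R/M.
\end{equation}
Let $a,s,C$ be as in Proposition~\ref{prop:GVNT}, and let $E(s,\cdot)$ be as in Theorem~\ref{thm:inverse}. Put $\varepsilon=r^{-C'}$, where $C'$ is sufficiently large in terms of $\bP$. We reduce Theorem~\ref{thm:main} to the following increment step.

\begin{proposition}\label{prop:increment}
Suppose that an $r$-colouring of $[N]$ has no monochromatic configuration~\eqref{eq:config} with distinct terms. Let $D'\geq\varepsilon^{-2}$ and $D=adD'$. Let $M'\geq\exp(D^3)$, $L=(M')^{E(s,D')}$ and $M=L^{4d}$. If $B(q,D,M)\subset[N]$, then there are $q^*\in\mathbb N$ and a colour class $A$ such that
\[
B(q^*,D',M')\subset S(q,D,L^2)\qquad\text{and}\qquad\delta_A(q^*,D',M')\geq\delta_A(q,D,M)+\varepsilon.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Proposition~\ref{prop:increment}]
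Let $J=\lceil2r/\varepsilon\rceil+1$, and define
\[
D_j=(ad)^{J-j}\lceil\varepsilon^{-2}\rceil,\qquad M_J=\lceil\exp(D_0^3)\rceil,\qquad M_j=M_{j+1}^{4dE(s,D_{j+1})}\quad(0\leq j<J).
\]
Then $\log D_0\leq r^{O(1)}$, and
\[
\log\log M_0\ll J(\log D_0)^{O(1)}\leq r^{O(1)}.
\]
So it suffices to prove that $R(\bP;r)\leq N$ for $N=D_0M_0$.

Suppose that some $r$-colouring of $[N]$ has no configuration of the required kind. With $q_0=1$ we have $B(q_0,D_0,M_0)\subset[N]$. Applying Proposition~\ref{prop:increment} repeatedly, we obtain $q_1,\ldots,q_J$. Each new box lies in $[N]$, since its elements are positive and at most $L^2q^D\leq Mq^D$ in the notation of the proposition.

At each step, one colour gains at least $\varepsilon$ in maximal density. By~\eqref{eq:mono}, every other colour loses at most $2L^2/M\leq\varepsilon/(2r)$. Thus the sum of $\delta_A(q_j,D_j,M_j)$ over the colour classes $A$ increases by at least $\varepsilon/2$ at each step. This sum lies in $[0,r]$, which contradicts the choice of $J$.

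For the lower bound, suppose that $\deg P_i\geq2$. Choose an integer $y_0\geq2$ such that $|P_i(y)|\geq y^{3/2}$ for $y\geq y_0$. Give each integer below $y_0$ its own colour, and use one further colour for each interval
\[
\big[y_0^{(3/2)^j},\,y_0^{(3/2)^{j+1}}\big),\qquad j\geq0.
\]
If $y$ lies in such an interval, then $|P_i(y)|$ exceeds its length. So $y$, $x$ and $x+P_i(y)$ cannot all lie in it. For large $r$, the first $r$ colours cover all integers up to $\exp\exp(cr)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:increment}]
Let $Y=B(q,aD',L^2)$, which is contained in $[N]$. Choose a colour class $A$ with $\E_{y\in Y}1_A(y)\geq1/r$, and put $\delta=\delta_A(q,D,M)$.

\textbf{The case $\delta<1/(2r)$.} Since $B(q,D',M')\subset S(q,aD',D'M')$, inequality~\eqref{eq:mono} applied to $Y$ gives
\[
\delta_A(q,D',M')\geq1/r-2D'M'/L^2\geq\delta+\varepsilon.
\]
So we can take $q^*=q$.

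\textbf{The case $\delta\geq1/(2r)$.} Choose $x_0$ such that $A$ has density $\delta$ on $X=x_0+B(q,D,M)$. Put $f=1_A-\delta$, so that $\E_{x\in X}f(x)=0$. A random element of $X$ or of $Y$ takes any given value with probability at most $L^{-2}$. Hence two terms of~\eqref{eq:config} coincide with probability $O(L^{-2})$, and our assumption on the colouring gives
\[
\E_{x\in X}\E_{y\in Y}\,1_A(y)\prod_{i=0}^k1_A(x+P_i(y))\ll L^{-2}.
\]
On the other hand,
\[
\prod_{i=0}^k1_A(x+P_i(y))=\delta^{k+1}+\sum_{i=0}^k\delta^if(x+P_i(y))\prod_{l>i}1_A(x+P_l(y)).
\]
The term $\delta^{k+1}$ contributes at least $2(2r)^{-k-2}$ to the average. So one of the other terms contributes at least $\beta=(2r)^{-k-2}/(k+1)$ in modulus.

Apply Proposition~\ref{prop:GVNT} with the weight $\theta=1_A$. We obtain a positive $q'\in S(q,a,\beta^{-C})$ such that the functions $g_x(n)=f(x+\sum_{m\leq D'}n_m(q')^m)$ satisfy
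\[
\E_{x\in X}\|g_x\|_{s,L}\geq\beta^C.
\]
By~\eqref{eq:compose} we have $S(q',D',D'L)\subset S(q,D,L^2)$. Together with~\eqref{eq:shift}, this shows that $\E_{x\in X}\,\mu_{s,L}(g_x)\ll1/L$.

Now apply Theorem~\ref{thm:inverse} in dimension $D'$ to each $g_x$, and average over $x\in X$. The mean $\mathfrak m$ of $g_x$ on the resulting random cell satisfies
\[
|\E\,\mathfrak m|\ll1/D',\qquad\E\,|\mathfrak m|\geq\beta^{O(1)}-O(1/D').
\]
We have $\max(\mathfrak m,0)=(\mathfrak m+|\mathfrak m|)/2$ and $D'\geq\varepsilon^{-2}$, and $C'$ is large. Therefore $\mathfrak m\geq\varepsilon$ for some $x$ and some cell $n+t\star[M']^{D'}$ with $t^{D'}M'\leq L$.

The mean of $g_x$ on this cell is the mean of $1_A-\delta$ on a translate of $B(tq',D',M')$. Hence $\delta_A(tq',D',M')\geq\delta+\varepsilon$. Finally,
\[
B(tq',D',M')\subset S(q',D',D'L)\subset S(q,D,L^2),
\]
so we can take $q^*=tq'$.
\end{proof}

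\end{document}
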